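\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\Fa}{{\mathfrak a}}
\newcommand{\Fg}{{\mathfrak g}}
\newcommand{\Fl}{{\mathfrak l}}
\newcommand{\Fo}{{\mathfrak o}}
\newcommand{\Fu}{{\mathfrak u}}
\newcommand{\Fv}{{\mathfrak v}}
\newcommand{\Fz}{{\mathfrak z}}
\newcommand{\Ad}{{\mathrm{Ad}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\bks}{\backslash}
\newcommand{\apair}[1]{\left\langle #1\right\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Cusp Forms on Kac--Moody Groups]{Cusp Forms on Kac--Moody Groups and the $L^2$-spectrum of Loop Groups over Number Fields}
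\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F70, 22E67; Secondary 20G44, 22E27}
\keywords{Kac--Moody Groups, Loop Groups, Cusp Forms, Poincar\'e Series, Eisenstein Series, Coadjoint Orbits}

\begin{abstract}
A canonical measure is constructed on the arithmetic quotient $X$, of full level, of any split Kac--Moody group of infinite type over a number field. We show that $L^2(X)$ always contains nonzero cusp forms. For untwisted loop groups we prove an orthogonal decomposition
$$
L^2(X)=\bigoplus_{\CO}L^2(X)_{\CO},
$$
where $\CO$ runs over the conjugacy classes of semisimple elements of the loop algebra whose eigenvalues involve only negative powers of the loop variable. Every summand is nonzero. The class $\CO=0$ gives the Eisenstein spectrum, and the other classes make up the cuspidal spectrum. The summands with anisotropic centralizer are determined explicitly.
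\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field with ring of adeles $\BA$. Let $G$ be a split Kac--Moody group over $F$, completed in the positive direction, whose generalized Cartan matrix is symmetrizable, indecomposable and not of finite type. The basic examples are the loop groups. Denote by $X$ the arithmetic quotient of $G$ of full level, taken over the interior of the Tits cone (see Section 2).

For a reductive group, the theory of automorphic forms starts from the Hilbert space $L^2(X)$ and its splitting into an Eisenstein part and a cuspidal part. A Kac--Moody group has no Haar measure, so even this starting point is a problem. One has to construct $L^2(X)$, to decide whether Eisenstein series exhaust it or cusp forms exist, and to account for the cusp forms if they do. We solve the first two problems for every $G$ as above. We treat the third when $G$ is the untwisted loop group of a split simple Lie algebra $\Fg$. Call a semisimple element of $\Fg\otimes F((t))$ \emph{polar} if its eigenvalues are linear combinations of negative rational powers of $t$. We prove that
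\begin{equation}\label{intro}
L^2(X)=L^2_{\mathrm{Eis}}(X)\oplus L^2_{\mathrm{cusp}}(X),\qquad
L^2_{\mathrm{cusp}}(X)=\bigoplus_{\CO\neq0}L^2(X)_{\CO},
\end{equation}
where $\CO$ runs over the $G(F)$-conjugacy classes of polar elements, and that every class occurs. By a cusp form we mean a square-integrable function all of whose constant terms vanish. No finiteness under Hecke or differential operators is imposed.

Eisenstein series on loop groups were introduced by Garland (\cite{G04}), who also proved Maass--Selberg relations for a pairing defined by unfolding (\cite{G07}). They were extended to number fields by Liu (\cite{L15}), and to cuspidal data on finite-dimensional Levi subgroups by Garland, Miller and Patnaik (\cite{GMP17}). Their convergence for general Kac--Moody groups is studied by Carbone, Garland, Lee, Liu and Miller (\cite{CGLLM}). For affine groups over function fields, Eisenstein series and a Tamagawa measure are discussed by Braverman and Kazhdan in \cite{BK13}. Kac--Moody Eisenstein series are known to have no generic Fourier coefficients (\cite{L15}, \cite{FKP14}), and the cuspidality proved in Section 3 is the adjoint form of this fact. To our knowledge, over number fields the space $L^2(X)$ has not been constructed before in this generality, and no description of its cuspidal part has been given.

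Several of the ideas we use come from elsewhere. The invariance of a measure under a countable equivalence relation is checked on generators, as in Feldman and Moore (\cite{FM77}). We compute periods by unfolding and discarding each double coset on whose stabilizer two characters disagree. This is a standard device; see \cite[Section 3]{JZ14} for the case of Bessel coefficients of Eisenstein series. Here it is combined with the orbit method of Kirillov (\cite{K62}) and Moore (\cite{M65}). The reduction to polar elements is modeled on the minimal $K$-types of Moy and Prasad (\cite{MP94}) and their refinement by Kim and Murnaghan (\cite{KM03}); Bremer and Sage (\cite{BS18}) have used minimal $K$-types for formal connections. The anisotropic summands in \eqref{intro} are analogous to compactly induced supercuspidal representations (\cite{Y01}, \cite{RY14}).

Section 2 constructs the measure (Theorem \ref{measure}) and the Poincar\'e series. Section 3 proves the existence of cusp forms in every type (Theorem \ref{generic}). Section 4 is devoted to loop groups and ends with the main result, Theorem \ref{main}.

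\section{The invariant measure and Poincar\'e series}

We define $X$ using only the parabolic subgroups of finite type. The measure is then obtained by descent from the quotient attached to the Borel subgroup.

\subsection{The arithmetic quotient}
We refer to \cite{Kac90} for Kac--Moody algebras, and to \cite{R16} and \cite[Chapter 8]{Mq18} for the complete group $G$ of Mathieu. Let $T$ be its split torus and $W$ its Weyl group. Let $\alpha_i$ and $\alpha_i^\vee$, $i\in I$, be the simple roots and coroots. We assume that each of these two families is linearly independent.

The Borel subgroup $B=TU$ is an affine group scheme over $\BZ$. Over $F$, the group $U$ is the inverse limit of the unipotent groups $U/U^{(n)}$, where $U^{(n)}$ corresponds to the roots of height at least $n$. For $J\subsetneq I$, let $U_J\subset U$ correspond to the positive roots outside the span of $\{\alpha_j\mid j\in J\}$. When $J$ is of finite type, we have the group scheme $P_J=M_JU_J$ with $M_J$ split reductive. We write $P_i$ for $P_{\{i\}}$.

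The group $G(F)$ has a Tits system with Borel subgroup $B(F)$ and Weyl group $W$. Hence it is the amalgam of the groups $P_J(F)$, for $J$ of finite type, along their intersections (\cite[II.1.7]{S80}).

Let $\hat\Fo$ be the profinite completion of the ring of integers of $F$. Let $K_J$ be the product of $P_J(\hat\Fo)$ and the standard maximal compact subgroup of $M_J(F_\infty)$. Put
$$
Z:=B(\BA)/K_\emptyset .
$$
The Iwasawa decomposition of $M_J(\BA)$ gives $Z=P_J(\BA)/K_J$. Thus the groups $P_J(\BA)$ act on $Z$, compatibly with inclusions. By the amalgam property, $G(F)$ acts on $Z$. Put
$$
Y_J:=P_J(F)\bks Z,\qquad Y:=Y_\emptyset .
$$
For a closed $F$-subgroup $V$ of $U$, the space $[V]:=V(F)\bks V(\BA)$ is compact, and we give it its invariant probability measure. In particular the spaces $Y_J$ are locally compact and second countable. We call $V$ \emph{open} if it contains some $U^{(n)}$.

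For $\gamma\in G(F)$, conjugation by $\gamma$ is an isomorphism between the open subgroups $U\cap\gamma^{-1}U\gamma$ and $\gamma U\gamma^{-1}\cap U$, and
\begin{equation}\label{conj}
\gamma(vz)=(\gamma v\gamma^{-1})(\gamma z),\qquad v\in(U\cap\gamma^{-1}U\gamma)(\BA),\ z\in Z.
\end{equation}
Indeed, by the Bruhat decomposition we may assume that $\gamma$ represents an element of $W$. Along a reduced expression the successive conjugates of $v$ stay in $U(\BA)$, so each step is an identity in some $P_i(\BA)$.

Put $\Fa=X_*(T)\otimes\BR$, and define $H:Z\to\Fa$ by $e^{\chi(H(ua))}=|\chi(a)|$ for $u\in U(\BA)$, $a\in T(\BA)$ and $\chi\in X^*(T)$. The induced map $Y\to\Fa$ is proper. Fix $\rho\in\Fa^*$ with $\rho(\alpha_i^\vee)=1$ for all $i$. Let $\CT\subset\Fa$ be the interior of the Tits cone, and put
$$
Z^\circ:=H^{-1}(\CT),\qquad Z^+:=G(F)Z^\circ,\qquad X:=G(F)\bks Z^+ .
$$
A Borel function on $X$ is by definition a $G(F)$-invariant Borel function on $B(F)\bks Z^+$. We extend such functions by zero to $Z$.

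\begin{lem}\label{proper}
(1) For every compact $C\subset\CT$ there is $N_C\geq1$ such that, for all $z\in Z$, at most $N_C$ cosets $\gamma\in B(F)\bks G(F)$ satisfy $H(\gamma z)\in C$.

(2) Let $Z^{++}$ be the set of $z$ with $\alpha_i(H(z))>0$ for all $i$. If $z$ and $\gamma z$ both lie in $Z^{++}$, then $\gamma\in B(F)$.
\end{lem}

\begin{proof}
For $\gamma\in P_i(F)\smallsetminus B(F)$, the Iwasawa decomposition of $\SL_2$ gives
$$
H(\gamma z)=s_iH(z)-e\,\alpha_i^\vee,\qquad e=\log\|(1,y)\|\geq0,
$$
for some $y\in\BA$, where $\|\cdot\|$ is the standard height on $\BA^2$. Let $w=s_{i_1}\cdots s_{i_\ell}$ be reduced, and write $\gamma\in B(F)wB(F)$ as $\gamma_1\cdots\gamma_\ell$ with $\gamma_j\in P_{i_j}(F)\smallsetminus B(F)$. Then
\begin{equation}\label{height}
H(\gamma z)=wH(z)-\sum_je_j\beta_j^\vee,\qquad e_j\geq0,\quad \beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}>0 .
\end{equation}
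Since $\rho(\beta_j^\vee)\geq1$, it follows that
\begin{equation}\label{drop}
\rho(H(z))-\rho(H(\gamma z))\geq\sum_{\alpha>0,\ w\alpha<0}\alpha(H(z))+\sum_je_j .
\end{equation}
In (2), if $w\neq1$, this inequality for $\gamma$ and for $\gamma^{-1}$ gives a contradiction.

In (1) we may assume that $H(z)\in C$. Choose $H_0$ with $\alpha_i(H_0)=1$ for all $i$. For small $\epsilon>0$, the set $C-\epsilon H_0$ lies in the convex hull of finitely many points of $\CT$, and at each of these points only finitely many positive roots are negative. Hence all but finitely many positive roots are at least $\epsilon$ on $C$. By \eqref{drop}, the length $\ell$ and the numbers $e_j$ are bounded in terms of $C$. So all the points $H(\gamma_j\cdots\gamma_\ell z)$ lie in a fixed compact subset of $\Fa$. Since $M_i(F)$ is discrete in $M_i(\BA)$, there are then boundedly many choices for $\gamma_\ell,\dots,\gamma_1$ in turn, each modulo $B(F)$ on the left.
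\end{proof}

\subsection{The measure}
Fix a Haar measure $\mathrm{d}a$ on $T(\BA)$. Define a Radon measure $\nu$ on $Y$ by
$$
\int_Yf\ud\nu=\int_{T(F)\bks T(\BA)}\int_{[U]}f(ua)e^{-2\rho(H(a))}\ud u\ud a .
$$
For a nonnegative Borel function $f$ on $Y$, put
$$
R_wf(z):=\sum_{\gamma\in B(F)\bks B(F)wB(F)}f(\gamma z),\qquad \theta f:=\sum_{w\in W}R_wf .
$$
These sums are countable, and $\theta f$ is $G(F)$-invariant.

\begin{lem}\label{symm}
For nonnegative Borel functions $f$ and $f'$ on $Y$,
$$
\int_Y(\theta f)f'\ud\nu=\int_Yf(\theta f')\ud\nu .
$$
\end{lem}

\begin{proof}
We have $R_{w_1w_2}=R_{w_2}R_{w_1}$ when the lengths add. So it suffices to show that each $R_{s_i}$ is symmetric, for then $R_w$ is adjoint to $R_{w^{-1}}$.

The linear form $2\rho-\alpha_i$ vanishes on $\alpha_i^\vee$, so it defines a positive character $\delta_i$ of $M_i(\BA)$. Let $\nu_i$ be the measure $\delta_i(m)^{-1}\ud u\ud m$ on $Y_{\{i\}}$, where $u\in[U_{\{i\}}]$ and $m\in M_i(F)\bks M_i(\BA)$. The Iwasawa integration formula on $M_i(\BA)$ shows that, for a suitable Haar measure $\mathrm{d}m$,
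$$
\int_{Y_{\{i\}}}(1+R_{s_i})f\ud\nu_i=\int_Yf\ud\nu .
$$
Therefore
$$
\int_Y\big((1+R_{s_i})f\big)f'\ud\nu=\int_{Y_{\{i\}}}\big((1+R_{s_i})f\big)\big((1+R_{s_i})f'\big)\ud\nu_i ,
$$
which is symmetric in $f$ and $f'$. For bounded functions of compact support we may subtract $\int ff'\ud\nu$. The general case follows by monotone convergence.
\end{proof}

Call a subset of $Z$ \emph{null} if its image in $Y$ is $\nu$-null. By Lemma \ref{symm}, the group $G(F)$ preserves null sets.

\begin{thm}\label{measure}
There is a unique measure $\mu$ on $X$ such that
\begin{equation}\label{unfold}
\int_X\theta f\ud\mu=\int_Yf\ud\nu
\end{equation}
for every nonnegative Borel function $f$ on $B(F)\bks Z^+$. It is $\sigma$-finite.
\end{thm}

\begin{proof}
Exhaust $\CT$ by compact sets $C_n$, $n\geq1$, and put
$$
f_0=\sum_n2^{-n}N_{C_n}^{-1}\,1_{C_n}\circ H .
$$
Then $0<\theta f_0\leq1$ on $Z^+$. Hence $h=f_0/\theta f_0$ satisfies $\theta h=1$ on $Z^+$. Define $\int_X\varphi\ud\mu:=\int_Y\varphi h\ud\nu$. Lemma \ref{symm} gives \eqref{unfold}. Uniqueness follows from $\varphi=\theta(\varphi h)$. By \eqref{unfold}, the image of $H^{-1}(C_n)$ in $X$ has finite measure.
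\end{proof}

We write $L^2(X)$ for $L^2(X,\mu)$. For $J$ of finite type, we give $Y_J$ the measure for which the analogue of \eqref{unfold} holds, with the sum taken over $B(F)\bks P_J(F)$. It is constructed like $\nu_i$ above.

\subsection{Poincar\'e series}
Let $V\subset U$ be open. We give $V(F)\bks Z$ the measure $\mathrm{d}z$ obtained by summing over the countable set $V(F)\bks B(F)$ and integrating against $\nu$. By the definition of $\nu$,
\begin{equation}\label{fiber}
\int_{V(F)\bks Z}f(z)\ud z=\int_{V(F)\bks Z}\int_{[V]}f(vz)\ud v\ud z .
\end{equation}
Let $L^2_c(V)$ be the space of square-integrable functions with compact support in $V(F)\bks Z^\circ$. Define the {\bf Poincar\'e series} of $f\in L^2_c(V)$ by
$$
\CP f(z):=\sum_{\gamma\in V(F)\bks G(F)}f(\gamma z).
$$
By Lemma \ref{proper} and the discreteness of $(B/U^{(n)})(F)$ in $(B/U^{(n)})(\BA)$, the number of nonzero terms is bounded independently of $z$. The Cauchy--Schwarz inequality and \eqref{unfold} then give $\CP f\in L^2(X)$. In the same way, every $\varphi\in L^2(X)$ is square-integrable on the compact subsets of $V(F)\bks Z^\circ$, and
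\begin{equation}\label{adjoint}
\apair{\CP f,\varphi}=\int_{V(F)\bks Z}f(z)\overline{\varphi(z)}\ud z .
\end{equation}
For $f\in L^2_c(V)$ and $f'\in L^2_c(V')$, a second unfolding gives the absolutely convergent expression
\begin{equation}\label{cosets}
\apair{\CP f,\CP f'}=\sum_{\gamma\in V(F)\bks G(F)/V'(F)}\int_{V_\gamma(F)\bks Z}f(\gamma z)\overline{f'(z)}\ud z,
\end{equation}
where $V_\gamma=V'\cap\gamma^{-1}V\gamma$.

If $J$ is of finite type and $f\in L^2_c(U_J)$ is $U_J(\BA)$-invariant, we call $\CP f$ a {\bf pseudo-Eisenstein series}. For two such series, \eqref{adjoint} is the usual pairing of the section of one with the constant term of the other. That pairing is therefore positive semidefinite.

\section{The cuspidality of generic Poincar\'e series}

Fix a nontrivial character $\psi$ of $F\bks\BA$ which is trivial on $\hat\Fo$. Define the generic character $\psi_U$ of $[U]$ by $\psi_U(u)=\psi(\sum_iu_i)$, where $u_i$ is the coordinate of $u$ along $\alpha_i$. Let $\mathcal W$ be the space of continuous $f\in L^2_c(U)$ with $f(uz)=\psi_U(u)f(z)$ for $u\in U(\BA)$. For $f\in\mathcal W$, the series $\CP f$ is bounded and everywhere defined. We compute its constant terms and its norm.

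Since $G$ is indecomposable and not of finite type, there is an imaginary root
$$
\beta=\sum_in_i\alpha_i,\qquad n_i>0\ \text{ and }\ \beta(\alpha_i^\vee)\leq0\ \text{ for all } i
$$
(\cite[Theorem 5.6]{Kac90}). For every $w\in W$, the difference $w\beta-\beta$ is a sum of simple roots, by induction on the length of $w$. Hence all the coefficients of $w\beta$ are positive.

\begin{lem}\label{roots}
Let $w\in W$.

(1) If $J\subsetneq I$, then $w^{-1}\alpha_i$ is a root of $U_J$ for some $i$.

(2) If $w\alpha_i$ is simple or negative for every $i$, then $w=1$.
\end{lem}

\begin{proof}
(1) Take $j\notin J$. The coefficient of $\alpha_j$ in $w^{-1}\beta=\sum n_iw^{-1}\alpha_i$ is positive. So it is positive in some $w^{-1}\alpha_i$.

(2) Let $S$ be the set of simple roots whose image is simple. If $\alpha_i\notin S$, then $w\alpha_i$ is negative and is not in the span of $wS$. If such an $\alpha_i$ exists, then $w\beta$ has a negative coefficient at some simple root outside $wS$, which is impossible. So $w$ keeps every simple root positive, and $w=1$.
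\end{proof}

Take $f\in\mathcal W$ and $J\subsetneq I$. Unfolding the constant term gives
$$
\int_{[U_J]}\CP f(uz)\ud u=\sum_{\gamma\in U(F)\bks G(F)/U_J(F)}\int_{V_\gamma(F)\bks U_J(\BA)}f(\gamma uz)\ud u,
$$
where $V_\gamma=U_J\cap\gamma^{-1}U\gamma$ has finite codimension in $U_J$. This converges absolutely because $\CP|f|$ is bounded. By \eqref{conj}, the term of $\gamma$ contains the inner integral
$$
\int_{[V_\gamma]}\psi_U(\gamma v\gamma^{-1})\ud v .
$$
We may take $\gamma=\dot wb$, where $\dot w$ represents $w\in W$ and $b\in B(F)$. Since $b$ normalizes $U_J$, Lemma \ref{roots}(1) shows that $\gamma V_\gamma\gamma^{-1}$ contains a simple root subgroup. Hence the inner integral is zero for every $\gamma$.

Next take $f,f'\in\mathcal W$ and apply \eqref{cosets} with $V=V'=U$. The double cosets are represented by the elements $\dot wa$ with $a\in T(F)$. By \eqref{fiber}, the term of $\gamma=\dot wa$ vanishes unless $\psi_U(\gamma v\gamma^{-1})=\psi_U(v)$ on $V_\gamma(\BA)$. This condition forces $w\alpha_i$ to be simple whenever it is positive. So $w=1$ by Lemma \ref{roots}(2), and then $a$ lies in $C_G(F)$, where $C_G=\bigcap_i\ker\alpha_i$. We obtain the following result.

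\begin{thm}\label{generic}
For $f\in\mathcal W$, the constant term of $\CP f$ along $U_J$ vanishes identically for every $J\subsetneq I$. For $f,f'\in\mathcal W$,
$$
\apair{\CP f,\CP f'}=\sum_{a\in C_G(F)}\int_{U(F)\bks Z}f(az)\overline{f'(z)}\ud z .
$$
In particular, $L^2(X)$ contains an infinite-dimensional space of cusp forms.
\end{thm}

\begin{proof}
Only the last assertion remains. Let $g\geq0$ be a nonzero continuous function of compact support on $T(F_\infty)$, invariant under the maximal compact subgroup and supported in $H^{-1}(\CT)$. Put $f(uaK_\emptyset)=\psi_U(u)g(a)$ for $u\in U(\BA)$ and $a\in T(F_\infty)$, and put $f=0$ elsewhere. Then $f\in\mathcal W$, and the formula shows that $\CP f\neq0$. Functions $g$ whose supports have disjoint images under $H$ give orthogonal series.
\end{proof}

\section{Polar elements and the decomposition for loop groups}

In this section $G$ is of untwisted affine type. Generic characters account for only a small part of the cuspidal spectrum, and to reach the rest we need the non-abelian Fourier expansion along open subgroups of $U$. Subsection 4.1 sets up this expansion. Subsections 4.2 and 4.3 concern the loop algebra alone, and show that any Fourier support leads to a polar element. The decomposition is proved in Subsection 4.4, and the anisotropic summands are computed in Subsection 4.5.

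Here $\CT$ is the half-space where the minimal positive imaginary root $\delta$ is positive. By \eqref{height}, the function $\delta\circ H$ is $G(F)$-invariant, so $Z^+=Z^\circ$.

\subsection{Fourier supports}
Let $V\subset U$ be open, with Lie algebra $\Fv$. Let $\Fv^*$ be the continuous dual of $\Fv$ over $F$, which is countable. Apply Moore's theorem on adelic nilmanifolds (\cite{M65}) to the finite-dimensional quotients of $V$. It gives a decomposition
$$
L^2([V])=\bigoplus_{O\in\Fv^*/V(F)}\pi_O
$$
into pairwise inequivalent irreducible representations of $V(\BA)$. The archimedean component of $\pi_O$ is the Kirillov representation attached to $\psi$ and the orbit $V(F_\infty)O$.

Let $\varphi$ be a Borel function on $V(F)\bks Z$ such that $\varphi_z:v\mapsto\varphi(vz)$ lies in $L^2([V])$ for almost all $z$. Projecting each $\varphi_z$ to $\pi_O$ defines a function $e_O\varphi$, almost everywhere. Define the {\bf Fourier support} $\Sigma_V(\varphi)\subset\Fv^*$ to be the union of the orbits $O$ with $e_O\varphi\neq0$. By \eqref{fiber}, if $\varphi\overline{\varphi'}$ is integrable, then
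\begin{equation}\label{disjoint}
\Sigma_V(\varphi)\cap\Sigma_V(\varphi')=\emptyset\quad\Longrightarrow\quad\int_{V(F)\bks Z}\varphi\overline{\varphi'}\ud z=0 .
\end{equation}
If $\gamma V\gamma^{-1}\subset U$, then \eqref{conj} and the invariance of null sets give
\begin{equation}\label{equiv}
\Sigma_V(\varphi\circ\gamma)=\gamma^{-1}\Sigma_{\gamma V\gamma^{-1}}(\varphi).
\end{equation}

\begin{lem}\label{restrict}
If $V'\subset V$ are open, then $\Sigma_{V'}(\varphi)$ is the image of $\Sigma_V(\varphi)$ under the restriction map $\Fv^*\to\Fv'^*$.
\end{lem}

\begin{proof}
There is a finite chain of subgroups from $V'$ to $V$, each normal in the next. So we may assume that $V'$ is normal in $V$. For a $V(F)$-orbit $\omega$ in $\Fv'^*$, let $L_\omega$ consist of the $\phi\in L^2([V])$ such that, for almost all $g\in V(\BA)$, the function $v'\mapsto\phi(v'g)$ involves only $V'(F)$-orbits contained in $\omega$. The spaces $L_\omega$ are right invariant, and $L^2([V])$ is their orthogonal sum. By left invariance under $V(F)$, a nonzero element of $L_\omega$ involves every $V'(F)$-orbit in $\omega$.

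By multiplicity one, each $\pi_O$ lies in a single $L_\omega$. It remains to see that $\omega$ is the image of $O$. As a representation of $V'(F_\infty)$, the space $L_\omega$ is a direct integral of Kirillov representations whose orbits lie in $V(F_\infty)\omega$. By \cite{K62}, the restriction of $\pi_O$ is a direct integral of those whose orbits lie in the image of $V(F_\infty)O$. Hence $\omega$ and the image of $O$ lie in one $V(F_\infty)$-orbit. The stabilizers are unipotent and have trivial Galois cohomology, so the two $V(F)$-orbits coincide.
\end{proof}

\subsection{Polar elements}
Let $\dot G$ be the split, simply connected, almost simple group underlying $G$, and let $\Fg$ be its Lie algebra. Put $k=F((t))$ and $\Fl=\Fg\otimes k$. The group $G(F)$ acts on $\Fl$ through $\dot G(k)$ and the loop rotations $t\mapsto at$, $a\in F^\times$. The constant coefficient of the Killing form is an invariant pairing. It identifies $\Fv^*$ with $\Fl/\Fv^\perp$ for every open $V\subset U$.

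Let $\mathbf c$ be the closed fundamental alcove, and let $x\in\mathbf c$ be a rational point. Give $\Fg_\alpha t^n$ the degree $\alpha(x)+n$, where $\alpha$ is a root of $\Fg$ or zero. We call the functions $\alpha+n$ \emph{affine weights}. Write $\Fl_x(s)$ for the homogeneous part of degree $s$, and $\Fl_{x,\geq s}$ and $\Fl_{x,>s}$ for the corresponding lattices. Let $J(x)\subsetneq I$ index the simple affine roots that vanish at $x$. We write $P_x=M_xU_x$ and $Y_x$ for the objects attached to $J(x)$. Every $J\subsetneq I$ arises in this way.

The group $M_x(F)$ preserves the grading, and $U_x$ has Lie algebra $\Fl_{x,>0}$. For $s\geq0$, the open subgroup $U_{x,s}:=\exp\Fl_{x,>s}$ is normal in $P_x$, and the dual of its Lie algebra is $\Fl/\Fl_{x,\geq-s}$.

For $\xi\in\Fl_x(s)$, let $\dot\xi\in\Fg$ be its value at $t=1$. Over a field $F((t^{1/N}))$ we have
\begin{equation}\label{shear}
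\xi=t^s\,\Ad(t^{-x})\dot\xi .
\end{equation}
Thus $\Fl_x(s)$ is identified with the part of degree $s$ of a finite grading of $\Fg$ by $\BQ/\BZ$, defined over $F$. It follows that the semisimple and nilpotent parts of $\xi$ again lie in $\Fl_x(s)$. It also follows that the eigenvalues of $\ad\,\xi$ lie in $\bar Ft^s$. Since the characteristic polynomial of $\ad\,\xi$ has coefficients in $k$,
\begin{equation}\label{denom}
\xi\in\Fl_x(s)\ \text{not nilpotent}\quad\Longrightarrow\quad(\dim\Fg)!\,s\in\BZ .
\end{equation}

Elements of $\bar k$ are Puiseux series in $t$. For $a\in\bar k$, let $a_-$ be the sum of its terms with negative exponent. The map $a\mapsto a_-$ is $\bar F$-linear and commutes with the Galois group of $\bar k/k$. Given $A\in\Fl$, choose a maximal $k$-torus $S$ whose Lie algebra contains the semisimple part $A_s$. Applying the map to $A_s\in X_*(S)\otimes\bar k$ gives an element $A_-\in\Fl$. It does not depend on $S$, because $\ad\,A_-$ acts by $a_-$ on the $a$-eigenspace of $\ad\,A_s$. The map $A\mapsto A_-$ is $G(F)$-equivariant. We call $A$ {\bf polar} if $A=A_-$.

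We say that $\Theta\in\Fl$ is {\bf adapted to $x$, with slopes} $r_1>\cdots>r_m>0$, if
$$
\Theta=\xi_1+\cdots+\xi_m,\qquad\xi_j\in\Fl_x(-r_j),
$$
where the $\xi_j$ are nonzero commuting semisimple elements. We allow $m=0$, in which case $\Theta=0$ and $r_m:=\infty$. By \eqref{shear}, an adapted element is polar, and its centralizer $\Fz$ in $\Fl$ is the common centralizer of the $\xi_j$.

\begin{lem}\label{normal}
Let $\Theta$ be adapted to $x$, and let $\sigma>-r_m$. Every element of $\Theta+\Fl_{x,\geq\sigma}$ is $U_x(F)$-conjugate to an element of $\Theta+(\Fz\cap\Fl_{x,\geq\sigma})$. Moreover,
\begin{equation}\label{pure}
A\in\Theta+\Fl_{x,\geq0}\quad\Longrightarrow\quad A_-\in U_x(F)\Theta .
\end{equation}
\end{lem}

\begin{proof}
Let $\Fz_j$ be the common centralizer of $\xi_1,\dots,\xi_j$, with $\Fz_0=\Fl$. There are graded decompositions $\Fz_{j-1}=\Fz_j\oplus[\xi_j,\Fz_{j-1}]$. Consider $\Theta+D$ with $D\in\Fl_{x,\geq\sigma}$, and let $e$ be the least degree in which the component $D_e$ is not in $\Fz$. Write
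$$
D_e\equiv\sum_j[\xi_j,E_j]\pmod{\Fz},\qquad E_j\in\Fz_{j-1}\cap\Fl_x(e+r_j).
$$
Then $E=\sum E_j$ lies in $\Fl_{x,>0}$. The bracket $[E_j,\xi_i]$ is zero for $i<j$, and has degree greater than $e$ for $i>j$. All terms of $[E,D]$ have degree at least $e+r_m+\sigma>e$. Hence conjugation by $\exp E$ changes nothing in degrees below $e$, and moves $D_e$ into $\Fz$. We repeat this. The degrees of the successive elements $E$ tend to infinity, so the product of the conjugations converges in $U_x(F)$.

For \eqref{pure}, we may now assume that $A=\Theta+D$ with $D\in\Fz\cap\Fl_{x,\geq0}$. Since $\ad\,D$ preserves a lattice, its eigenvalues have no terms with negative exponent. Since $D$ commutes with $\Theta$, we get $A_-=\Theta$.
\end{proof}

\subsection{Reduction to a polar element}
Consider the lattices $\Fl_{x,\geq-s}$, with $x\in\mathbf c$ and $s\geq0$ rational. For $s>0$, the lattice $\Fl_{x,>-s}$ is one of them. By a {\bf support system} we mean a nonempty family $\Sigma$ of cosets of these lattices with the following two properties.
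\begin{itemize}
\item[(S1)] If $L\subset L'$ are two of the lattices, a coset of $L'$ belongs to $\Sigma$ if and only if it contains a coset of $L$ that belongs to $\Sigma$.
\item[(S2)] The set of cosets of $\Fl_{x,\geq-s}$ that belong to $\Sigma$ is stable under $P_x(F)$.
\end{itemize}
By Lemma \ref{restrict} and \eqref{equiv}, the Fourier supports $\Sigma_{U_{x,s}}(\varphi)$ of a nonzero $\varphi\in L^2(X)$ form a support system. So do the cosets that meet a given $G(F)$-orbit in $\Fl$.

\begin{prop}\label{reduce}
Every support system contains a coset $\Theta+\Fl_{x,\geq0}$ with $\Theta$ adapted to $x$.
\end{prop}

\begin{proof}
Call $(x,\Theta,s)$ \emph{admissible} if $\Theta$ is adapted to $x$ with slopes $r_1>\cdots>r_m$, if $0\leq s<r_m$, and if $\Theta+\Fl_{x,\geq-s}\in\Sigma$. By (S1), the triple $(x,0,s)$ is admissible for large $s$. We must find an admissible triple with $s=0$.

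Fix a sequence of slopes for which admissible triples exist. We claim that $s$ attains a minimum among them. Given such a triple, consider the real pairs $(x',s')$, with $x'\in\mathbf c$ and $s'\geq0$, such that
\begin{itemize}
\item every affine weight occurring in $\xi_j$ takes the value $-r_j$ at $x'$, for each $j$;
\item every affine weight occurring in $\Fl_{x,\geq-s}$ is at least $-s'$ at $x'$.
\end{itemize}
Only finitely many of these conditions are not automatic, so they define a rational polyhedron containing $(x,s)$. The coordinate $s'$ attains its minimum on it at a rational point, and by (S1) this point gives an admissible triple $(x',\Theta,s')$ with the same slopes. For bounded $s$, only finitely many such polyhedra occur. This proves the claim.

Take $(x,\Theta,s)$ with $s$ minimal, and suppose that $s>0$. By (S1), there is $\eta\in\Fl_x(-s)$ with
$$
\Theta+\eta+\Fl_{x,>-s}\in\Sigma .
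$$
By Lemma \ref{normal} and (S2), we may assume that $\eta$ commutes with all the $\xi_j$. Let $\eta=\eta_s+\eta_n$ be its Jordan decomposition. The common centralizer of $\dot\xi_1,\dots,\dot\xi_m,\dot\eta_s$ in $\Fg$ is a graded reductive subalgebra containing $\dot\eta_n$. Apply the graded Jacobson--Morozov theorem over $F$ in this subalgebra. It gives a semisimple $h\in\Fl_x(0)$ with integral eigenvalues, such that
$$
[h,\xi_j]=0,\qquad[h,\eta_s]=0,\qquad[h,\eta_n]=2\eta_n .
$$
If $\eta_n=0$, we take $h=0$. Conjugating all the data by $M_x(F)$, as (S2) allows, we may assume that $h$ is a rational coweight of the standard torus with $\alpha_i(h)\geq0$ for $i\in J(x)$.

Put $x'=x+\epsilon h$, with $\epsilon>0$ small and rational. Then $x'\in\mathbf c$ and $\Fl_{x,>-s}\subset\Fl_{x',>-s}$. At $x'$, the elements $\xi_j$ and $\eta_s$ keep their degrees, while $\eta_n$ has degree $-s+2\epsilon$. By (S1),
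$$
\Theta+\eta_s+\Fl_{x',>-s}\in\Sigma ,
$$
and $\Fl_{x',>-s}=\Fl_{x',\geq-s'}$ for some rational $s'$ with $0\leq s'<s$. The minimality of $s$ forces $\eta_s\neq0$. Hence $(x',\Theta+\eta_s,s')$ is admissible, with the longer sequence of slopes $r_1>\cdots>r_m>s$.

By \eqref{denom}, all slopes are positive multiples of $1/(\dim\Fg)!$. So the sequence can be lengthened only finitely often, and we reach $s=0$.
\end{proof}

\subsection{Orthogonality and completeness}
Let $\CO$ be a $G(F)$-conjugacy class of polar elements. Apply Proposition \ref{reduce} to the cosets that meet $\CO$, and use \eqref{pure}. We find that $\CO$ contains an element adapted to some $x$.

For $\Theta$ adapted to $x$, let $O(x,\Theta)$ be the $U_x(F)$-orbit of $\Theta$ in $\Fl/\Fl_{x,\geq0}$. Let $L^2_c(x,\Theta)$ be the space of $f\in L^2_c(U_x)$ with $\Sigma_{U_x}(f)\subset O(x,\Theta)$. Define $L^2(X)_\CO$ to be the closed span of the series $\CP f$ with $f\in L^2_c(x,\Theta)$, where $(x,\Theta)$ runs over the pairs with $\Theta\in\CO$ adapted to $x$.

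By \eqref{adjoint}, for $\varphi\in L^2(X)$ we have
\begin{equation}\label{detect}
\varphi\perp\CP L^2_c(x,\Theta)\quad\Longleftrightarrow\quad e_{O(x,\Theta)}\varphi=0 .
\end{equation}
Indeed, one may take for $f$ the restriction of $e_{O(x,\Theta)}\varphi$ to any compact subset of $U_x(F)\bks Z^\circ$ that is a union of $U_x(\BA)$-orbits.

\begin{lem}\label{relevant}
Let $f\in L^2_c(x,\Theta)$ and $f'\in L^2_c(x',\Theta')$. The term of a double coset in \eqref{cosets} vanishes unless the double coset contains an element $\gamma$ with $\gamma\Theta'=\Theta$.
\end{lem}

\begin{proof}
Suppose that the term of $\gamma$ is nonzero. By \eqref{disjoint}, the Fourier supports of $f\circ\gamma$ and $f'$ along $V_\gamma=U_{x'}\cap\gamma^{-1}U_x\gamma$ meet. The annihilator of the Lie algebra of $V_\gamma$ is $\Fl_{x',\geq0}+\gamma^{-1}\Fl_{x,\geq0}$. By Lemma \ref{restrict} and \eqref{equiv}, there are therefore $u\in U_x(F)$, $u'\in U_{x'}(F)$ and an element
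$$
A\in\gamma^{-1}u(\Theta+\Fl_{x,\geq0})\cap u'(\Theta'+\Fl_{x',\geq0}).
$$
By \eqref{pure}, $A_-$ lies in both $\gamma^{-1}U_x(F)\Theta$ and $U_{x'}(F)\Theta'$. This proves the lemma.
\end{proof}

\begin{prop}\label{sum}
The space $L^2(X)$ is the orthogonal Hilbert sum of the spaces $L^2(X)_\CO$.
\end{prop}

\begin{proof}
Orthogonality follows from Lemma \ref{relevant}. Let $\varphi\in L^2(X)$ be nonzero. Proposition \ref{reduce}, applied to its Fourier supports, gives $\Theta$ adapted to some $x$ with $e_{O(x,\Theta)}\varphi\neq0$. By \eqref{detect}, $\varphi$ is not orthogonal to the summand attached to the class of $\Theta$.
\end{proof}

\begin{prop}\label{nonzero}
Every $L^2(X)_\CO$ is nonzero.
\end{prop}

\begin{proof}
Take $\Theta\in\CO$ adapted to $x$, and let $O$ be the $U(F)$-orbit of its image in $\Fu^*$. Choose a smooth vector $\phi\in\pi_O\subset L^2([U])$ with $\phi(1)=1$. It factors through some $U/U^{(n)}$. Since the $\alpha_i$ are linearly independent, we can choose $a\in T(\BA)$ whose finite part makes $\phi$ right invariant under $aU(\hat\Fo)a^{-1}$, and whose infinite part makes $\alpha_i(H(a))>0$ for all $i$.

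Let $\Omega$ be a small compact neighborhood of $1$ in the quotient of $T(F_\infty)$ by its maximal compact subgroup. Define $f\in L^2_c(U)$ by
$$
f(uaa'K_\emptyset)=\phi(u),\qquad u\in U(\BA),\ a'\in\Omega,
$$
and by $f=0$ elsewhere. It is supported in $Z^{++}$. By Lemma \ref{proper}(2) and the discreteness of $T(F)$, for $\Omega$ small enough we have
$$
\CP f(uaa'K_\emptyset)=\sum_{\zeta\in T(F)\cap K_\emptyset}\phi(\zeta u\zeta^{-1}),\qquad a'\in\Omega .
$$
This is a finite sum. Its projection to $\pi_O$ is the sum over those $\zeta$ which stabilize $O$, and takes a positive value at $u=1$. Hence $O\subset\Sigma_U(\CP f)$. Lemma \ref{restrict} gives $e_{O(x,\Theta)}\CP f\neq0$, and \eqref{detect} shows that $L^2(X)_\CO\neq0$.
\end{proof}

For $\CO=0$, the space $L^2_c(x,0)$ consists of the $U_x(\BA)$-invariant functions in $L^2_c(U_x)$. Hence $L^2(X)_0$ is the closed span $L^2_{\mathrm{Eis}}(X)$ of the pseudo-Eisenstein series. By \eqref{detect}, its orthogonal complement is the space $L^2_{\mathrm{cusp}}(X)$ of functions whose constant terms along all $U_J$, $J\subsetneq I$, vanish almost everywhere.

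\subsection{The anisotropic summands}
Call $\CO$ \emph{anisotropic} if the centralizer $\dot G_\Theta$ of $\Theta\in\CO$ in $\dot G$ is anisotropic over $k$. We use the following facts from Bruhat--Tits theory (\cite{KP23}). The enlarged building of a connected reductive $k$-group is the set of Galois-fixed points in its enlarged building over a finite Galois extension, every such extension being tame. It is a single point when the group is anisotropic. The group $G(F)$ acts on the building of $\dot G$ over $k$, with strict fundamental domain $\mathbf c$, and the stabilizer of $x\in\mathbf c$ is $P_x(F)$.

\begin{lem}\label{rigid}
Let $\CO$ be anisotropic, and let $\Theta,\Theta'\in\CO$ be adapted to $x$ and $x'$, respectively. If $\gamma\in G(F)$ and $\gamma\Theta'=\Theta$, then $x=x'$ and $\gamma\in P_x(F)$.
\end{lem}

\begin{proof}
Choose a maximal $F$-torus $S$ of $\dot G$ whose Lie algebra contains all the $\dot\xi_j$. Take a finite Galois extension $k'$ of $k$ that splits $S$ and over which $t^x$ is defined. By \eqref{shear}, $t^{-x}St^x$ is a split maximal torus of $\dot G_\Theta$ over $k'$. Its apartment contains $x$, because the apartment of $S$ contains the origin.

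Over $k'$, the group $\dot G_\Theta$ is a Levi subgroup of $\dot G$, and its enlarged building is the union of the apartments of its split maximal tori. So $x$ is the unique Galois-fixed point of this union. The same holds for $\gamma x'$. Hence $\gamma x'=x$, and the lemma follows.
\end{proof}

Fix $\Theta\in\CO$ adapted to $x$. Let $L^2(Y_x)_\Theta$ be the space of square-integrable functions on $P_x(F)\bks Z^\circ$ whose Fourier support along $U_x$ lies in the image of $P_x(F)\Theta$. By Lemma \ref{rigid}, only the point $x$ and elements of $P_x(F)\Theta$ occur in the definition of $L^2(X)_\CO$. For a function $f$ occurring there, put
$$
f^\flat(z)=\sum_{\gamma\in M_x(F)}f(\gamma z).
$$
These functions span a dense subspace of $L^2(Y_x)_\Theta$, by the argument used for \eqref{detect}. By Lemmas \ref{relevant} and \ref{rigid}, only double cosets contained in $P_x(F)$ contribute to \eqref{cosets}. Hence $\apair{\CP f,\CP f'}$ equals the inner product of $f^\flat$ and $f'^\flat$ on $Y_x$. Together with Propositions \ref{sum} and \ref{nonzero}, this proves our main result.

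\begin{thm}[Main]\label{main}
Let $G$ be an untwisted loop group over a number field $F$. There is an orthogonal Hilbert sum decomposition
$$
L^2(X)=\bigoplus_\CO L^2(X)_\CO,
$$
indexed by the $G(F)$-conjugacy classes $\CO$ of polar elements of $\Fg\otimes F((t))$, with the following properties.
\begin{enumerate}
\item Every summand is nonzero.
\item $L^2(X)_0=L^2_{\mathrm{Eis}}(X)$, and $L^2_{\mathrm{cusp}}(X)=\bigoplus_{\CO\neq0}L^2(X)_\CO$.
\item If $\CO$ is anisotropic and $\Theta\in\CO$ is adapted to $x$, then summation over $P_x(F)\bks G(F)$ extends to a unitary isomorphism from $L^2(Y_x)_\Theta$ onto $L^2(X)_\CO$.
\end{enumerate}
\end{thm}

For example, take $\Fg=\mathfrak{sl}_2$. A nonzero polar element has eigenvalues $\pm q$ in the standard representation, where $q$ lies in $\sqrt d\,t^{-1}F[t^{-1}]$ or in $\sqrt d\,t^{-1/2}F[t^{-1}]$ for some $d\in F^\times$. Its class is anisotropic unless $q\in t^{-1}F[t^{-1}]$. The generic Poincar\'e series of Section 3 account only for a class with $q=\sqrt d\,t^{-1/2}$.

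\section{Final Remark}

Theorem \ref{main} is a coarse decomposition, comparable with the decomposition along cuspidal supports for a reductive group. We have not proved a Plancherel formula inside $L^2_{\mathrm{Eis}}(X)$, nor an explicit description of the summands whose centralizer is isotropic, and we have not studied the action of Hecke operators. In indefinite type, our results are limited to Theorems \ref{measure} and \ref{generic}.

\end{document}
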